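\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\scal}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

\title{On the generic well-posedness of the motion by curvature\\ of networks through singularities}
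\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that, for an open and dense set of initial data, the motion by curvature of a planar network without endpoints is well posed until the network disappears. The flow meets finitely many singularities, has a unique continuation through each of them, and depends continuously on the initial network. Every singularity has a unique blowup, of multiplicity one, which is a standard cross, a Brakke spoon, a lens, a three-ray star or a circle.
\end{abstract}

\section{Introduction}

A regular network is a finite union of embedded planar curves which meet three at a time, at angles of $\frac23\pi$. It moves by curvature if the normal velocity of each curve equals its curvature and the angles are preserved. This is the gradient flow of length, and the basic model of grain growth in two dimensions. For short times the problem is well posed \cite{BR,MNT,GMP}. In finite time, however, edges and whole regions disappear.

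The expectation formulated in the survey \cite{MNPS} is that, at least for generic initial networks, the evolution is unique and is regular outside a discrete set of times. The analysis of singularities in \cite{MNPS,MNP0} rests on two assumptions. The first is that blowups have multiplicity one, which was proved in \cite{MNP2} for networks with at most two junctions. The second is that blowups are unique, which Pluda and Pozzetta \cite{PP} proved for compact nondegenerate blowups. The flow can be restarted after a singularity \cite{INS,LMPS}, but in general in several ways, and these works do not exclude an accumulation of singular times. Accumulation was excluded in \cite{NS} for symmetric networks with two junctions. For weak solutions, stability is known up to the first singular time \cite{FHLS} and beyond the disappearance of a circle \cite{FHMM}.

The closest work on generic singularities is due to Chang \cite{Chang}. She observed that a change of areas separates simultaneous collapses, and she proved that four of the shrinkers with one region are linearly unstable. In the positive direction, spoon-shaped networks are treated in \cite{Pluda} and symmetric lenses in \cite{Lens,BN}. The stability of the lens without symmetry is listed as open in \cite{Chang}. For smooth surfaces the corresponding program was carried out in \cite{CM,CCMS,BK,DHS}, where the comparison principle plays a central role. Networks have no such principle.

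We prove the expected picture for the whole life of the flow, with any number of junctions. The terminology is fixed in Section~\ref{sec:prel}.

\begin{teo}\label{thm:main}
Let $G$ be a connected graph without endpoints, with $2m$ triple junctions, and let $\mathcal N_G$ be the space of regular networks $G\to\R^2$ of class $H^2$. There is an open and dense set $\mathcal O\subset\mathcal N_G$ such that the following hold for every $\Gamma_0\in\mathcal O$.
\begin{enumerate}
\item The motion by curvature starting from $\Gamma_0$ has a unique continuation through each of its singularities. It has finitely many singular times $T_1<\dots<T_n$, and at time $T_n$ it vanishes as a round point.
\item At each time $T_i$ with $i<n$ there is exactly one singular point. The blowup there is unique and has multiplicity one. Either it is a standard cross, the curvature stays bounded and one edge shrinks with nonzero speed; or it is a Brakke spoon, a lens or a three-ray star. The second case occurs exactly $m$ times.
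\item The number $n$ and the types of the blowups are locally constant on $\mathcal O$. The times $T_i$, and the network at any regular time, depend continuously on $\Gamma_0$.
\end{enumerate}
\end{teo}

Uniqueness refers to the class of continuations introduced in \cite{INS}, see Definition~\ref{def:cont}. A collapsing spoon leaves an edge with a free end, and this edge is erased. We do not treat fixed endpoints, nor uniqueness among weak solutions.

None of the three collapses in Theorem~\ref{thm:main} can be removed by a perturbation.

\begin{teo}\label{thm:stable}
Suppose that at its first singular time a motion by curvature has exactly one singular point, and that one blowup there is a Brakke spoon, a lens or a three-ray star of multiplicity one. Then the same holds for all nearby initial data. These singularities are of Type~I, and the rescaled flows converge exponentially fast.
\end{teo}

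The main tool is that a variation of the flow is the derivative of a solution of the heat equation on the moving network. This gives a maximum principle for the areas swept between nearby flows, with constants that ignore curvature and short edges. It allows us to differentiate the flow through its singularities. A backward uniqueness argument then shows that every perturbation at a late time is approximated by perturbations of the initial network. Here the coefficients blow up at the critical rate, and the argument closes thanks to an explicit bound on an expander. The same heat equation decides the stability of the shrinkers.

Several ingredients come from earlier work. Special solutions of the heat equation on networks appear in \cite{INS}, following work of Neves on Lagrangian flows. General solutions and a three-annulus lemma are used for Lagrangian flows in \cite{LSS}, and the stability of Lagrangian shrinkers is expressed through one-forms in \cite{LZ}. Perturbing initial data along the linearized flow is an idea of \cite{SX}. Excluding multiplicity through the growth of the gap between two sheets is in the spirit of \cite{BK}. Our integral estimates adapt those of \cite{MNT,MNPS,MNP0}.

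\bigskip
\textbf{Organization.} Section~\ref{sec:prel} collects definitions and known results. In Section~\ref{sec:cont} we study the flow right after a singularity. Section~\ref{sec:est} contains curvature estimates that tolerate short edges and topological changes, and in Section~\ref{sec:blow} we use them to classify blowups. Section~\ref{sec:stab} deals with stable and unstable collapses and proves Theorem~\ref{thm:stable}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:gen}.

\section{Preliminaries}\label{sec:prel}

\subsection{Networks and motion by curvature}

A \emph{regular network} is an embedded closed curve, or an embedding of a finite connected graph whose vertices, the \emph{junctions}, have order three and whose edges are regular $C^1$ curves meeting at angles of $\frac23\pi$. Loops and multiple edges are allowed. We use the same words for complete networks with unbounded edges. A \emph{region} is a bounded component of the complement. The space $\mathcal N_G$ is a Banach manifold.

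We write $s$ for arclength, $\tau$ for the unit tangent, $\nu$ for its counterclockwise rotation, $\theta$ for the angle of $\tau$, and $k=\theta_s$. Modulo $\frac\pi3$, the angle $\theta$ is continuous on the whole network. Along a motion by curvature, $\partial_t$ is the time derivative in the normal direction.

At a junction we orient the three edges outwards. The symbol $\sum$ denotes the sum over them and, in integral identities, also over all junctions. If the junction has velocity $v$, then $k=\scal{v,\nu}$, and $\lambda=\scal{v,\tau}$ is a linear combination of the three curvatures. The derivative along the trajectory of the junction is $D=\partial_t+\lambda\partial_s$. We have
\begin{gather}
\sum k=\sum\lambda=\sum\lambda k=0,\qquad k_s+\lambda k=D\theta\ \text{ on each of the three edges},\label{eq:junction}\\
k_t=k_{ss}+k^3,\qquad \ddt\int F\de s=\int(F_t-k^2F)\de s-\sum\lambda F.\label{eq:evol}
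\end{gather}
The area of a region $\Omega$ with $n$ corners has derivative $(n-6)\frac\pi3$. If $n<6$, we denote by $T_\Omega$ the time at which this affine function vanishes.

By Huisken's monotonicity formula, the length of $\Gamma_t$ in any ball of radius $r$ is at most $\Lambda r$, with $\Lambda$ locally uniform in $\Gamma_0$. All constants may depend on $\Lambda$ and on a bound $N$ for the number of edges.

By \cite{GMP}, every $\Gamma_0\in\mathcal N_G$ generates a geometrically unique motion, which is smooth for $t>0$ and continuous in $C^1$ at $t=0$. It is obtained by a contraction argument for a system with smooth nonlinearities, so it depends smoothly on $\Gamma_0$. It stays embedded, and it extends as long as the curvature is bounded and no edge shrinks \cite{GMP,MNPS}.

We use the local regularity theory in the following form. It is obtained from \cite[Theorems 1.3 and 1.5, Remarks 1.4 and 1.6]{INS}, since in each case the monotonicity formula bounds the Gaussian density ratios at small scales by a number close to $\frac32$.

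\begin{teo}[\cite{INS}]\label{thm:reg}
\begin{enumerate}
\item If motions by curvature converge as measures, in an open set of space-time, to a smooth motion of multiplicity one, then they converge smoothly there. If a blowup at $(x_0,T)$ is empty, or is a line or a standard triod of multiplicity one, then near $x_0$ the flow extends smoothly to time $T$.
\item \emph{(Pseudolocality.)} Let $M$ be a regular network in an open set $U$, let $K\subset U$ be compact and $\eps>0$. There is $\delta>0$ such that every motion which is initially $\delta$-close to $M$ in $C^1(U)$ remains $\eps$-close to $M$ in $C^1(K)$ for $t\le\delta$, as long as it exists, and satisfies $|\partial_s^jk|\le C_jt^{-(j+1)/2}$ in $K$.
\end{enumerate}
\end{teo}

\begin{rem}\label{rem:walk}
For each unit vector $e$, every junction has an edge with $\scal{\tau,e}\ge\frac12$. Consider a sequence of networks with $\int k^2$ locally bounded, and junctions converging to a point $x$. Follow such edges. As long as they collapse in the limit, $\scal{\cdot,e}$ increases along the path, so no edge is repeated. Hence the limit contains an arc leaving $x$ with $\scal{\tau,e}\ge\frac12$. In particular it is not a single curve near $x$.
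\end{rem}

\subsection{Blowups and shrinkers}

The rescaled motion at $(x_0,T)$ is
\[
\widetilde\Gamma_\sigma=\frac{\Gamma_t-x_0}{\sqrt{2(T-t)}},\qquad \sigma=-\tfrac12\log(T-t).
\]
Its normal velocity is $\phi=k+\scal{x,\nu}$. Let $\mathrm d\mu=e^{-|x|^2/2}\mathrm ds$ and $\G=\int\mathrm d\mu$. Then $\G(\widetilde\Gamma_\sigma)$ has derivative $-\int\phi^2\de\mu$ and decreases to a limit $\Theta$.

A \emph{blowup} is a limit of the measures $\widetilde\Gamma_{\sigma_j}$ with $\sigma_j\to\infty$. The blowups form a compact connected set, on which $\G=\Theta$. Changing $\sigma_j$ by $o(1)$, we may assume that $\int\phi^2\de\mu\to0$. Then the edges converge in $C^1_{\rm loc}$, some of them collapsing to points and some of them possibly overlapping, and the limit arcs satisfy $\phi=0$, see \cite[Section 8]{MNPS}. Along a limit arc the quantity
\begin{equation}\label{eq:c}
c=-\scal{x,\nu}e^{-|x|^2/2}
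\end{equation}
is constant. The arc is radial if $c=0$, and bounded otherwise.

A \emph{shrinker} is a complete regular network with $\phi=0$. A \emph{one-region shrinker} consists of a closed convex curve with at least one junction, and of a half-line issuing from each junction.

\begin{teo}\label{thm:CG}
\begin{enumerate}
\item \emph{(Chen and Guo \cite{CG}; see also the appendix of \cite{Chang}.)} Up to rotations there are seven one-region shrinkers: the Brakke spoon, the lens, the fish, the rocket, and the stars with three, four and five rays. The spoon and the three-ray star cross the unit circle at exactly three points. The lens is symmetric about two orthogonal axes and crosses it at exactly four points. None of these points is a junction.
\item \emph{(Chang \cite{Chang}.)} The fish, the rocket and the stars with four and five rays are $F$-unstable. That is, each has a compactly supported variation along which the second variation of the Gaussian energy is negative, however the center and the scale of the Gaussian are varied.
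\end{enumerate}
\end{teo}

The proof of the second item uses numerical values of the parameters of these shrinkers. We take both items as given.

\subsection{Simple singularities}

A \emph{standard cross} is a pair of lines meeting at an angle of $\frac\pi3$. Let $\K$ be a line, two half-lines at an angle of $\frac23\pi$, a standard triod, or a standard cross. There is a unique connected regular tree $\E$ asymptotic to $\K$ such that $\sqrt t\,\E$ moves by curvature, see \cite{MS}, \cite[Section 4]{INS} and \cite[Section 11]{MNPS}. For the line and the triod, $\E=\K$. For the cross, $\E$ has a straight middle edge on the bisector of the acute sectors, and four convex arms, each of which turns by $\frac\pi6$.

\begin{defn}\label{def:cont}
A network $M$ is \emph{conical} if it is smooth and regular away from one point, its \emph{vertex}, near which it consists of $C^1$ arcs whose tangent half-lines form one of the four cones $\K$.

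A \emph{continuation} of $M$ is a smooth motion $\Gamma_t$, $0<t\le\delta$, which converges to $M$ as $t\to0$, as measures and in $C^1$ away from the vertex. We require that $|k|\le C/\sqrt t$, that all edges are longer than $\sqrt t/C$, and that near the vertex $\Gamma_t$ is a connected tree.
\end{defn}

\begin{defn}\label{def:simple}
A singular time $T$ is \emph{simple} if there is exactly one singular point and one of the following occurs.
\begin{itemize}
\item \emph{Flip.} The curvature is bounded, the length $\ell$ of one edge tends to zero with $\ell'(T^-)<0$, and $\Gamma_T$ is conical with a standard cross.
\item \emph{Stable collapse.} The rescaled motion converges smoothly on compact sets to a spoon, a lens or a three-ray star.
\end{itemize}
We let $M=\Gamma_T$, except that for the spoon we erase the edge ending at the singular point. We shall see that $M$ is conical, and the flow proceeds as its continuation.
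\end{defn}

A flip preserves the number of junctions, and a stable collapse lowers it by two. Across a flip the networks are continuous as varifolds, so the monotonicity formula and the convergence to blowups described above remain valid.

\subsection{Variations}

A \emph{form} is a function $u$ on the oriented edges which changes sign with the orientation. We identify it with $u\de s$. Its \emph{period} around a region is its integral along the boundary. We set
\[
\|u\|_*=\sup\Big\{\Big|\int_Ju\de s\Big|:\ J\text{ an arc contained in an edge}\Big\}.
\]
A form along a motion is \emph{admissible with defect $m$} if locally it equals $h_s$, where the \emph{potential} $h$ is continuous across junctions and satisfies
\[
\textstyle\sum h_s=0,\qquad |h_t-h_{ss}|\le m.
\]
If $m=0$, we call both $u$ and $h$ \emph{caloric}. Periods of admissible forms are constant in time. The restriction of a smooth function $f(x,t)$ satisfies $\sum f_s=0$ and $f_t-f_{ss}=\partial_tf-\nabla^2f(\tau,\tau)$. Hence smooth closed one-forms of the plane are admissible, and the functions in
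\[
W=\operatorname{span}\{1,\ x_1,\ x_2,\ |x|^2+2t\}
\]
are caloric. Their derivatives are the normal components of the Killing fields.

Let $V$ be the derivative of a family of motions with respect to a parameter. We call $u=\scal{V,\nu}$ a \emph{variation}. Differentiating the flow and the angle condition gives
\begin{equation}\label{eq:lin}
u_t=u_{ss}+k^2u,\qquad \textstyle\sum u=0,\qquad u_s+\lambda u\ \text{ is the same on the three edges}.
\end{equation}
For the last condition, note that $u_s+k\scal{V,\tau}$ is the variation of $\theta$, and that $k\scal{V,\tau}-\lambda u=\det(V,v)$ does not depend on the edge. Now \eqref{eq:lin} says that $u\de s+u_s\de t$ is closed on the track of each edge, and that the three restrictions to the trajectory of a junction agree. So \emph{variations are caloric}. Time translations and parabolic dilations give the caloric forms $k$ and $\scal{x-x_0,\nu}+2(T-t)k$. Up to sign, the period of a variation is the variation of the area.

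\begin{lemma}\label{lem:max}
Let $w$ be admissible with defect $m$ on $[t_0,t_1]$. Suppose that each region around which $w$ has nonzero period contains a fixed disc during this interval. Then
\[
\|w(t)\|_*\le C\big(\|w(t_0)\|_*+m(t-t_0)\big),
\]
where $C$ depends only on $N$, the total length, the radii of the discs and an upper bound for $t_1-t_0$.
\end{lemma}

\begin{proof}
Let $z_i$ be the centers of the discs. Subtracting multiples of the forms $\mathrm d\arg(x-z_i)$, with coefficients at most $C\|w(t_0)\|_*$, we may assume that $w$ has a global potential $h$. If $h$ has a maximum at a junction, the three derivatives $h_s$ are nonpositive and add up to zero. So they vanish, $h_{ss}\le0$ and $Dh=h_t$. The usual maximum principle therefore applies to $\pm h$.
\end{proof}

Where the flow has bounded geometry, interior estimates bound all derivatives of a variation by its norm $\|\cdot\|_*$. In rescaled variables, a globally defined caloric function satisfies
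\begin{equation}\label{eq:mono}
\frac{\mathrm d}{\mathrm d\sigma}\int h^2\de\mu=-\int(2h_s^2+\phi^2h^2)\de\mu .
\end{equation}
This is the weighted monotonicity formula, whose junction terms cancel because $\sum h_s=\sum\lambda=0$ and $\sum\tau=0$.

\begin{defn}
A \emph{family} is a continuous map $p\mapsto\Gamma^p$ from an open subset of a Banach space to smooth regular networks, whose restrictions to finite-dimensional affine subspaces are $C^1$. Statements about derivatives in $p$ always refer to these restrictions. A family is \emph{rich} if, for every $p$, its variations are dense in $L^2(\Gamma^p)$.
\end{defn}

\section{Continuation past a singularity}\label{sec:cont}

\subsection{Existence, uniqueness and differentiability}

For networks of bounded curvature, existence is proved in \cite{INS} and uniqueness in a topological class in \cite{Saez}. We need dependence on parameters, so we give a direct argument.

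\begin{lemma}\label{lem:liouville}
Let $0\le a<1$, and let $E_t$, $a<t\le1$, be a smooth motion of complete trees with $|k|\le C/\sqrt{t-a}$. Suppose that $E_t$ has length at most $C\sqrt t$ in $B_{K\sqrt t}$, and that outside this ball it consists of uniformly Lipschitz graphs over the half-lines of $\K$, asymptotic to them. Suppose that, as $t\to a$, it converges in $C^1_{\rm loc}$ to $\sqrt a\,\E$, or to $\K$ away from the origin if $a=0$. Then $E_t=\sqrt t\,\E$.
\end{lemma}

\begin{proof}
The caloric form $\scal{x,\nu}-2tk$ has a potential $h=\beta-2t\theta$, where $\beta_s=\scal{x,\nu}$ and $\beta_t=2\theta-k\scal{x,\tau}$. It grows at most quadratically, and as $t\to a$ it tends locally uniformly to a constant. The maximum principle, with the supersolution $(1+|x|^2+6t)^2$ as a barrier, shows that $h$ is constant. So $E_t/\sqrt t$ is an expander asymptotic to $\K$, and it equals $\E$.
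\end{proof}

By pseudolocality, the lemma applies to every limit of parabolic rescalings of a continuation at its vertex $x_0$. Hence $(\Gamma_t-x_0)/\sqrt t\to\E$ smoothly on compact sets.

\begin{lemma}\label{lem:exist}
Let $M$ be conical, with vertex $0$. Let $M_j$ be regular networks, and let $a_j\to0$ be such that, in $C^1_{\rm loc}$,
\begin{itemize}
\item[(a)] $M_j\to M$ away from $0$;
\item[(b)] $M_j/\sqrt{a_j}\to\E$;
\item[(c)] $M_j/r_j\to\K$ away from $0$, whenever $r_j\to0$ and $r_j/\sqrt{a_j}\to\infty$.
\end{itemize}
Then the motions $\Gamma^j_t$ starting from $M_j$ at time $a_j$ exist up to a common time $\delta>0$, and they subconverge, smoothly for $t>0$, to a continuation of $M$.
\end{lemma}

\begin{proof}
By pseudolocality there is $K$ such that, for large $j$ and up to a fixed time, $\Gamma^j_t$ is regular outside $B_{K\sqrt t}$, and near the origin this part consists of graphs of small slope over $\K$. Fix a small $\eta$. Let $t_j$ be the first time at which $\Gamma^j_t/\sqrt t$ is not $\eta$-close to $\E$ in $C^1(B_{3K})$. Up to $t_j$, pseudolocality gives $|k|\le C/\sqrt{t-a_j}$ and edges longer than $\sqrt t/C$. So the flow exists beyond $t_j$.

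Suppose that $t_j\to0$ along a subsequence. We may assume $a_j/t_j\to a$, and $a<1$ by (b) and pseudolocality. After rescaling by $\sqrt{t_j}$, the flows subconverge to a motion as in Lemma~\ref{lem:liouville}. Thus $\Gamma^j_{t_j}/\sqrt{t_j}\to\E$, a contradiction. Hence $t_j$ is bounded below, and the above bounds give the conclusion.
\end{proof}

We call a collection $(M^p)$ of conical networks \emph{tame} if:
\begin{itemize}
\item the vertex $x(p)$ is continuous and $C^1$ in $p$;
\item away from the vertex, $(M^p)$ is a family;
\item the tangents are continuous, jointly with $p$, up to the vertex;
\item the variations are bounded, locally uniformly in $p$.
\end{itemize}

\begin{prop}\label{prop:cont}
Every conical network has exactly one continuation. If $(M^p)$ is tame, then locally in $p$ the continuations $\Gamma^p_t$ form a family for each small $t>0$. If $u_0$ is a variation of $M^p$, the corresponding variation $u$ of $\Gamma^p_t$ satisfies
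\begin{equation}\label{eq:trace}
\limsup_{t\to0}\|u(t)-\alpha\|_*\le C\|u_0-\alpha\|_*
\end{equation}
for every smooth closed one-form $\alpha$ defined near $M^p$.
\end{prop}

\begin{proof}
\step{Existence.} Let $r_j\to0$ and $a_j=r_j^4$. Replace $M$ by $\sqrt{a_j}\,\E$ in $B_{r_j}$, interpolate the graphs in $B_{2r_j}\setminus B_{r_j}$, and apply Lemma~\ref{lem:exist}.

\step{Uniqueness.} Let $\Gamma_t$ and $\Gamma'_t$ be continuations. Both are modelled on $\E$. So, as $a\to0$, there are maps $\Phi:\Gamma_a\to\Gamma'_a$ with unit speed at the junctions and
\[
|\Phi(x)-x|\le o(1)(|x|+\sqrt a),\qquad |\Phi_s-\tau|=o(1).
\]
At a junction $\Phi$ rotates the three tangents by the same angle. Hence the networks $(1-\xi)x+\xi\Phi(x)$, $\xi\in[0,1]$, are regular. Every sequence of them with $a\to0$ satisfies (a)--(c), so their motions exist up to time $\delta$ with uniform bounds. The variation in $\xi$ has norm $\|\cdot\|_*=o(1)$ at time $a$, and by Lemma~\ref{lem:max} at all later times. By interior estimates, $\Gamma_t=\Gamma'_t$.

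\step{Dependence on $p$.} If $p_j\to p$, the networks $\Gamma^{p_j}_{a_j}$ satisfy (a)--(c) when $a_j\to0$ fast enough. With uniqueness, this gives continuity.

Now let $p$ vary in a finite-dimensional ball. The cone of $M^p$ is a rotation of $\K$ by a continuous angle $\vartheta(p)$. Choose $C^1$ functions $\vartheta_j\to\vartheta$ uniformly, and then $r_j\to0$ with $r_j|\nabla\vartheta_j|\le1$. Glue as above, with the expander centered at $x(p)$ and rotated by $\vartheta_j(p)$. The glued networks are $C^1$ in $p$. Their variations are uniformly bounded, and agree with those of $M^p$ outside $B_{2r_j}(x(p))$. Their motions converge to $\Gamma^p_t$, locally uniformly in $p$.

Let $p_j\to p$, and let $u_j$ be the variation of the $j$-th motion at $p_j$ in a fixed direction. Lemma~\ref{lem:max} gives, for small $t$,
\[
\|u_j(t)-\alpha\|_*\le C\|u_0-\alpha\|_*+C_\alpha t+o(1).
\]
So $u_j$ subconverges smoothly for $t>0$ to a caloric form satisfying \eqref{eq:trace}. By the Stone--Weierstrass theorem, $\|u_0-\alpha\|_*$ can be made arbitrarily small. Hence the difference of two such limits tends to zero as $t\to0$, and it vanishes by Lemma~\ref{lem:max}. The derivatives in $p$ therefore converge locally uniformly, and the limit is $C^1$.
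\end{proof}

\subsection{Density of variations}

A \emph{test form} for $M$ is a smooth closed one-form defined near $M$ which vanishes near the vertex, if there is one. Test forms are dense in $L^2(M)$.

\begin{prop}\label{prop:dense}
Let $\Gamma_t$, $0<t\le\delta$, be the continuation of a conical network $M$, or the motion starting from a regular $H^2$ network $M$. Let $\mathcal U$ be a linear space of caloric forms such that
\[
\inf_{u\in\mathcal U}\ \limsup_{t\to0}\|u(t)-\alpha\|_*=0
\]
for every test form $\alpha$. Then $\mathcal U$ is dense in $L^2(\Gamma_t)$ for every $t>0$.
\end{prop}

\begin{proof}
Suppose that $v(t_1)\ne0$ is orthogonal to $\mathcal U$. Solve backwards in time the adjoint problem
\[
v_t+v_{ss}=0,\qquad\textstyle\sum v=0,\qquad v_s\ \text{ is the same on the three edges}.
\]
By \eqref{eq:evol} and \eqref{eq:lin}, $\int uv\de s=0$ for all $u\in\mathcal U$ and $t\le t_1$. Put $I=\int v^2$ and $J=\int v_s^2$, and let $\omega(t)$ be the largest speed of a junction. Then
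\begin{equation}\label{eq:IJ}
I'=2J-\int k^2v^2-\sum\lambda v^2,\qquad J'=2\int v_{ss}^2+\int k^2v_s^2 .
\end{equation}
At each junction at least two edges have length bounded below; we call two such edges the arms of the junction.

\step{Step 1: $v(t)\to0$ in $L^2$ as $t\to0$.} The function $g=v_s$ is continuous, and it satisfies $g_t+g_{ss}=k^2g$ and $\sum g_s=0$. Hence $\int|v_s|$ is nondecreasing in $t$, and $\|v\|_\infty^2\le C(1+I)$ near $t=0$. Since $\int k^2+\omega$ is integrable in time, \eqref{eq:IJ} shows that $I$ is bounded. So $v$ is uniformly bounded in $BV$, and it subconverges in $L^2$ as $t\to0$. Integrating by parts,
\[
\Big|\int\alpha v\Big|=\Big|\int(\alpha-u)v\Big|\le C\|u-\alpha\|_*\qquad\text{for all }u\in\mathcal U.
\]
Therefore every limit is orthogonal to all test forms.

\step{Step 2: the speed of the junctions.} A junction modelled on a static triod has speed $o(t^{-1/2})$. The two junctions created from a cross have speed $(d+o(1))/(2\sqrt t)$, where $d$ is their distance from the origin in $\E$. On $\E$ we have $\scal{x,\nu}=2k$. So the position vector sweeps an area $\int|k|=\frac\pi3$ along the two arms of a junction. The swept set contains the triangle of height $d$ cut from the acute sector, whose area is $d^2/\sqrt3$. Thus
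\begin{equation}\label{eq:speed}
\limsup_{t\to0}\,t\omega^2\le\frac{\pi}{4\sqrt3}<\frac12 .
\end{equation}

\step{Step 3: $I$ does not tend to zero.} We use logarithmic convexity, as in \cite{LM}. Put $F=J/I$ and $w=v_{ss}+Fv$. By \eqref{eq:IJ},
\[
IF'\ge2\|w\|_2^2+F\sum\lambda v^2 .
\]
At a junction write $v=\scal{Z,\nu}$ with $Z\in\R^2$. Then $|\sum\lambda v^2|\le\frac34\omega|Z|^2\le\frac32\omega(v_1^2+v_2^2)$, where $v_1,v_2$ are the values on the arms.

The function $e=v_s^2+Fv^2$ satisfies $e_s=2v_sw$ and $\int e=2J$. Integrate $e_s$ along disjoint initial pieces of the arms, of fixed length. The sum of $Fv_i^2$ over all arms is then at most $CJ+2\sqrt J\,\|w\|_2$. Consequently
\[
IF'\ge2\|w\|_2^2-3\omega\sqrt J\,\|w\|_2-C\omega J\ge-\big(\tfrac98\omega^2+C\omega\big)J .
\]
By \eqref{eq:speed}, $F\le Ct^{-2/3}$. Finally \eqref{eq:IJ} gives
\[
(\log I)'\le2F+C\omega(1+\sqrt F)\le Ct^{-5/6},
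\]
which is integrable. These estimates hold as long as $I>0$, so $I$ is bounded below. This contradicts Step 1.
\end{proof}

In particular, a rich family remains rich as long as it flows smoothly. Also, the motions starting from a chart of $\mathcal N_G$ form a rich family at small positive times.

\section{Curvature estimates}\label{sec:est}

\subsection{Trees with short edges}

The constants in the next lemma do not depend on the lengths of the edges.

\begin{lemma}\label{lem:tree}
Let $\Gamma_t$, $0\le t<t_1\le4$, be a smooth motion in $B_2$ with no cycle contained in $B_2$. Suppose that $B_2\setminus B_1$ contains no junctions, and that $|\partial_s^jk|\le\eps\le1$ there for $j\le5$.
\begin{enumerate}
\item If $\eps$ and the initial value of $\int k^2$ tend to zero, then so does $\sup_t\int k^2$.
\item If $\int k^2\le1$ at all times, then for $t\ge t_0>0$ we have $|k|+|k_s|\le C(t_0)$. Moreover, every caloric function $h$ satisfies $\|h_s(t)\|_{H^1(\Gamma_t\cap B_1)}\le C(t_0)\sup|h|$ for $t\ge t_0$.
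\end{enumerate}
\end{lemma}

\begin{proof}
All integrals carry a cutoff which equals $1$ on $B_{3/2}$. Its derivatives produce errors supported in the annulus, which are controlled by hypothesis and by interior estimates, and we omit them.

Given a small $r$, call an edge short if its length is less than $r$. The short edges form a forest. Removing its leaves one at a time, we obtain the following principle.
\begin{itemize}
\item[$(*)$] Suppose that at each junction a quantity has zero sum, or has equal values, up to an error $q$. Then its supremum is at most $C$ times the sum of $q$, of its supremum on the long edges, and of its oscillations along the short edges.
\end{itemize}
On long edges the usual interpolation inequalities hold at scale $r$.

\step{Item 1.} Let $y=\int k^2$ and $Z=\int k_s^2$. By $(*)$, $\sup k^2\le C(y+\sqrt{yZ})$. By \eqref{eq:junction} and \eqref{eq:evol},
\[
y'\le-2Z+\int k^4+\sum\lambda k^2+C\eps^2\le C(y^{3/2}+y^3+\eps^2),
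\]
and the claim follows.

\step{Item 2: the curvature.} Let $m_j=\sup|\partial_s^jk|$. Since $\sum Dk=0$, the sum $q=\sum k_{ss}=\sum(\lambda^2k-k^3)$ is cubic in the curvatures. The function $f=k_s+\lambda k$ has equal values at each junction. Also $(*)$ gives $m_0\le C(r^{-1/2}+rm_1)$ for all small $r$, that is, $m_0^3\le C(1+m_1)$.

Let $X=\|k_{sss}\|_2+X_0$, with $X_0$ a large constant, and take $r=X^{-1/3}$. Then $(*)$ gives
\[
m_2\le C(r^{-5/2}+m_0^3),\qquad m_1\le C(r^{-3/2}+rm_2+m_0^2).
\]
Together these imply $m_j\le Cr^{-j-1/2}$ for $j\le2$. In the same way, $m_0\le CY^{1/4}$ and $m_1\le CY^{3/4}$ for $Y=1+\|k_{ss}\|_2$. Now
\[
\ddt\int k_{ss}^2=-2\int k_{sss}^2+\int(9k^2k_{ss}^2+16kk_s^2k_{ss})-\sum(2k_{ss}k_{sss}+\lambda k_{ss}^2).
\]
The middle integral is at most $CX^{5/3}$.

Give weight $j+1$ to $\partial_s^jk$. At a junction, $k_{sss}-Df$ is a polynomial of weight $4$ in the values of $k,k_s,k_{ss}$. So the contribution of the junction is $-2D(qf)$ plus a polynomial of weight $7$ in these values. Each of its monomials has at least three factors, so it is at most $Cr^{-11/2}=CX^{11/6}$. Adding the terms $2qf$ of all junctions to $\int k_{ss}^2$, we obtain a function $H$ with
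\[
H'\le-X^2+C,\qquad \tfrac12Y^2-C\le H\le CX^{5/3}.
\]
Hence $Y$, $m_0$, $m_1$ and $\int m_2\de t$ are bounded after any positive time.

\step{Item 2: caloric functions.} Let $u=h_s$ and $\sup|h|=1$. The energy identities for $h$ and for $u$ bound $\iint u^2$ and then $\iint u_s^2$. For the latter, the junction term $\sum\lambda u^2$ is absorbed by $(*)$. Next, use \eqref{eq:lin} and $u_{ss}=Du-\lambda u_s-k^2u$ to get
\[
\ddt\Big(\int u_s^2-\sum\lambda u^2\Big)=-2\int u_{ss}^2+\int(3k^2u_s^2+4kk_suu_s)+\sum\big(\lambda u_s^2+2k^2uu_s-u^2D\lambda\big).
\]
Here $|D\lambda|\le C(1+m_2)$, and $(*)$ applies to both $u$ and $u_s$. So the right-hand side is at most $C(1+m_2)\|u\|_{H^1}^2$. Gronwall's lemma concludes the proof.
\end{proof}

\subsection{Flows with small dissipation}

\begin{prop}\label{prop:small}
Let $U\subset\R^2$ be open and let $I$ be an open interval. Let $\Gamma^j_t$, $t\in I$, be motions whose only singularities are finitely many flips. Assume that $\int_I\int_{\Gamma^j_t\cap K}k^2\to0$ for every compact $K\subset U$.

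Then a subsequence converges as measures in $U$, for every $t$, to a fixed locally finite union $M$ of segments with multiplicities. Call vertices the finitely many points near which $M$ is not a line. On compact subsets of $U\times I$ the following hold for large $j$.
\begin{enumerate}
\item Away from the vertices there are no junctions, and the arcs converge smoothly to $M$.
\item There are no flips.
\item If a fixed neighborhood of a vertex contains no cycles, then $k\to0$ uniformly near this vertex.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\ddt\int\chi\de s=\int(k\scal{\nabla\chi,\nu}-\chi k^2)\de s$, the limit measure does not depend on $t$. Call a sequence of times good if $\int k^2\to0$ locally. Every subinterval contains good times. Along them the edges converge in $C^1$ to segments. Embedded arcs cannot cross, so by Remark~\ref{rem:walk} the vertices are exactly the limits of junctions along good times.

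\step{Step 1: no junctions away from the vertices.} Suppose that $B_{4r_0}(z)\Subset U$ contains no vertex, while there are junctions converging to $z$ at times converging to a point of $I$. Choose an earlier good time $t_0$, at distance less than $r_0^2$. At this time $B_{3r_0}(z)$ contains no junction. Junctions move continuously, also through flips, so every circle $|x-z|=\rho\in(r_0,2r_0)$ is later crossed by one.

By the maximal inequality in the variable $|x-z|$, we can choose $\rho=\rho_j$ such that
\[
\int_I\int_{\{||x-z|-\rho|<r\}}k^2\le\eps_jr\qquad\text{for all }r\le r_0,
\]
with $\eps_j\to0$. Let a junction cross this circle at $(y,t')$, and put $r_i=2^{-i}r_0$. For $i\ge1$ choose $t_i\in[t'-r_i^2,t')$ with $r_i\int_{B_{2r_i}(y)}k^2\le o(1)$ at time $t_i$, uniformly in $i$. This is possible by the mean value theorem; if the interval contains $t_0$, we take $t_i=t_0$.

At time $t_0$ there is no junction in $B_{r_0}(y)$. For large $i$ there is one in $B_{r_i}(y)$ at time $t_i$, because junctions have bounded speed just before $t'$. So for some $i=i(j)$ there is no junction in $B_{r_i}(y)$ at time $t_i$, and there is one in $B_{r_i/2}(y)$ at time $t_{i+1}$. Rescale these two networks by $r_i$ around $y$. Both have $\int_{B_1}k^2\to0$. The rescaled dissipation between the two times tends to zero, so they have the same limit in $B_1$. But the first limit has no vertex and the second has one, a contradiction.

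\step{Step 2: smooth convergence.} If the support of $\chi\ge0$ contains no junctions, then $\partial_t|k|\le|k|_{ss}+|k|^3$ gives
\[
\ddt\int\chi|k|\de s\le C\int_{\operatorname{spt}\chi}(|k|+k^2)\de s .
\]
Starting from a good time, we see that the total curvature tends to zero uniformly in time. So each arc is locally a graph of small slope, and interior estimates prove item 1.

\step{Step 3: no flips.} Fix a cutoff $\chi\ge0$ with compact support in $U$, constant near each vertex. Let $\zeta\ge0$ be a nonzero smooth $\frac\pi3$-periodic function which vanishes near the finitely many directions of $M$ in $\operatorname{spt}\chi$. Define
\[
Q(t)=\int\chi\,\zeta(\theta)\,k\,\scal{x,\nu}\de s .
\]
For large $j$, $\zeta(\theta)=0$ on the support of $\nabla\chi$ by item 1, and $Q=0$ at good times. We have $\theta_t=k_s$, $\partial_t\scal{x,\nu}=k-k_s\scal{x,\tau}$ and $\partial_s\scal{x,\nu}=-k\scal{x,\tau}$. An integration by parts then gives, between flips,
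\[
Q'=\int\chi\,\zeta(\theta)k^2\de s-\sum\chi\,\zeta(\theta)\,D\theta\,\scal{x,\nu}=\int\chi\,\zeta(\theta)k^2\de s ,
\]
because $\sum\nu=0$.

Moreover $Q$ is continuous across flips. To see this, solve $g''+g=\zeta$ with $g$ $\frac\pi3$-periodic, and put $\xi=g(\theta)\tau+g'(\theta)\nu$. Then $\xi_s=\zeta(\theta)k\nu$ and $\sum\xi=0$. So $Q=-\int\scal{\partial_s(\chi x),\xi}\de s$, which is a continuous function of the varifold.

It follows that $\chi\zeta(\theta)k^2=0$ between any two good times. However, right after a flip the network is close to the expander of the cross, along which $\theta$ sweeps an interval of length $\frac\pi3$. Hence there is no flip where $\chi>0$.

\step{Step 4.} By items 1 and 2, Lemma~\ref{lem:tree} applies around a vertex, starting from a good time. It gives $\int k^2\to0$ and a bound for $k_s$. By $(*)$, $k\to0$ uniformly.
\end{proof}

\section{Classification of blowups}\label{sec:blow}

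In this section $\Gamma_t$, $t_*\le t<T<\infty$, is a motion with at least one junction. Its singularities are flips, which may accumulate only at $T$. We consider its blowups at a point $(x_0,T)$.

\begin{lemma}\label{lem:radial}
There is $R_0$ such that every blowup consists of radial half-lines outside $B_{R_0}$.
\end{lemma}

\begin{proof}
View a blowup as a graph, obtained by contracting the collapsed edges, whose arcs are geodesics of the metric $e^{-|x|^2}|\mathrm dx|^2$. The unit tangents at each vertex add up to zero. Suppose that the blowups $\Sigma_j$ have vertices or nonradial arcs farther and farther from the origin. There are at most $N$ nonradial arcs. So, along a subsequence, there is $\rho$ such that the arcs crossing $\partial B_\rho$ have constants \eqref{eq:c} tending to zero, and the vertices either stay in $B_{\rho-1}$ or diverge.

Let $r=|x|$, and let $\psi\in[0,\frac\pi2]$ be the angle between an arc and the radial direction. Let $R=R_j$ be the first radius beyond $\rho$ at which there is a vertex or $\sin\psi=\frac12$. Then $R_j\to\infty$. Since $r\sin\psi\,e^{-r^2/2}$ is constant on each arc, the angles $\psi_i$ at the crossings of $\partial B_\rho$ satisfy
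\begin{equation}\label{eq:psi}
\psi_i\le CRe^{-R^2/2}.
\end{equation}

Let $m(r)=e^{r^2/2}\int_r^\infty e^{-a^2/2}\de a$. Then $m'=rm-1<0$ and $m/r\ge1/(1+r^2)$. The first variation of $\G$ along the field $-m(r)\partial_r$ gives
\[
\G(\Sigma_j\setminus B_\rho)=m(\rho)e^{-\rho^2/2}\sum_i\cos\psi_i+\int_{\Sigma_j\setminus B_\rho}\Big(\frac mr-m'\Big)\sin^2\psi\de\mu .
\]
Since $|k|\le r$, Remark~\ref{rem:walk} provides a path of length $c/R$, starting at radius $R$, on which $\sin\psi\ge\frac14$. So the last integral is at least $cR^{-3}e^{-R^2/2}$. Let $\Sigma_j'$ be obtained by replacing $\Sigma_j\setminus B_\rho$ with radial half-lines from the crossings. By \eqref{eq:psi}, for large $j$,
\begin{equation}\label{eq:drop}
\Theta-\G(\Sigma_j')\ge cR^{-3}e^{-R^2/2}.
\end{equation}

Subdivide the arcs in $B_\rho$ into a fixed number of short geodesics. Along a subsequence the resulting graph is fixed, and its vertices converge. Regard $\G(\Sigma_j')$ as a value of the function
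\[
S(P)=\sum_{a\sim b}\operatorname{dist}(P_a,P_b)+\sum_{\text{crossings}}\int_{|P_i|}^\infty e^{-r^2/2}\de r
\]
of the positions of the vertices, where the distance is taken in the above metric. Near the limit configuration $S$ is subanalytic, and it is analytic on the open set where adjacent vertices are distinct.

We use the \L ojasiewicz inequality in the form of \cite{Kurdyka}: a differentiable subanalytic function $f$ on a bounded open set satisfies $|\nabla f|\ge c|f|^\gamma$ where $|f|$ is small and nonzero, for some $\gamma<1$. We apply it to $S-\Theta$. At $\Sigma'_j$ the gradient has components only at the crossings, so it is at most $CRe^{-R^2/2}$ by \eqref{eq:psi}. For the same reason $S\to\Theta$, because the outer parts of $\Sigma_j$ converge to radial half-lines. This contradicts \eqref{eq:drop}.
\end{proof}

\begin{teo}\label{thm:class}
Assume that
\begin{itemize}
\item[\rm(H)] there are no two regions whose areas are both multiples of $T-t$ on some interval $[t_0,T)$.
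\end{itemize}
Then there are no flips at times close to $T$, and at each point $x_0$ one of the following holds.
\begin{enumerate}
\item Near $x_0$ the flow extends smoothly to time $T$.
\item All blowups are standard crosses of multiplicity one, formed by two junctions joined by a shrinking edge.
\item All blowups are rotations of a single one-region shrinker, of multiplicity one, and the convergence to them is smooth.
\end{enumerate}
If the area of a region tends to zero, then the third case occurs at some point.
\end{teo}

\begin{proof}
\step{Step 1: the inner network.} Rescale the flow parabolically at $(x_0,T)$. Any limit is a flow $\sqrt{-2t}\,\Sigma$, where $\Sigma$ is a blowup. Locally for $t<0$, the function $k-\scal{x,\nu}/(2t)$ tends to zero in $L^2$ of space-time.

Where the limit is radial, the dissipation therefore tends to zero. By Lemma~\ref{lem:radial} and Proposition~\ref{prop:small}, for each $R$ and large $\sigma$ the network $\widetilde\Gamma_\sigma$ consists of almost radial arcs, without junctions, in $\{R_0+\frac12\le|x|\le R\}$.

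In a parabolic ball of radius $r$ at bounded distance from the origin, the dissipation is at most $o(1)+Cr^3$. Rescaling again by radii which tend to zero slowly, we can apply item 2 of Proposition~\ref{prop:small}. So for large $\sigma$ there are no flips in any given ball $B_R$.

Hence $F_\sigma=\widetilde\Gamma_\sigma\cap B_{R_0+1}$ eventually moves smoothly, with a fixed combinatorial type. The area of a region enclosed by $F_\sigma$ is affine in $t$ and is $O(T-t)$, so it is a multiple of $T-t$. By (H), $F_\sigma$ has at most one cycle.

The limit of \eqref{eq:c} is defined on all edges, including the collapsed ones. It has zero sum at each junction and vanishes on the arcs leaving $F_\sigma$. So it vanishes off the cycle, and is constant along the cycle. In particular, a junction which is not on the cycle converges to the origin, since elsewhere its three edges cannot all be radial.

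\step{Step 2: there is a cycle.} The limit of the cycle encloses a positive area, so its constant $c$ is not zero. It is therefore a strictly convex radial graph around the origin. There are no edges inside the cycle, as they would form another cycle. Any other junction, or any other component, would have to reach the origin across the cycle. So there are none.

At each junction of the cycle the third edge is thus an outward half-line. Along the cycle, $\scal{x,\tau}$ is negative at the start of each edge and positive at its end, so no edge collapses. Every blowup is then a one-region shrinker of multiplicity one. Case 3 follows from Theorems~\ref{thm:reg} and~\ref{thm:CG}, since the set of blowups is connected.

\step{Step 3: there is no cycle.} Now all blowups are cones and all junctions converge to the origin. By Proposition~\ref{prop:small}, the curvature of $\widetilde\Gamma_\sigma$ tends to zero locally uniformly. By Remark~\ref{rem:walk}, a component with a junction divides the plane, in the limit, into sectors of angle at most $\frac23\pi$, and no other component fits in such a sector. So $F_\sigma$ is a single tree with junctions, or a union of arcs converging to one line.

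Let $g(\sigma)$ be the least distance between two points of $\widetilde\Gamma_\sigma$ on a common circle $\partial B_r$, with $1\le r\le2$. We claim that there are $L,\delta>0$ such that
\begin{equation}\label{eq:gap}
g(\sigma+L)\ge\min\{\delta,2g(\sigma)\}\qquad\text{for large }\sigma.
\end{equation}
Fix $L\ge1$, and suppose that $\sigma_j\to\infty$, $g(\sigma_j+L)\to0$ and $g(\sigma_j+L)<2g(\sigma_j)$. Rescale so that $\sigma_j$ corresponds to $t=-\frac12$, and $\sigma_j+L$ to $t_L=-\frac12e^{-2L}$. The value $g(\sigma_j+L)$ is attained by two adjacent arcs which converge to the same half-line, say the positive $x$-axis. Their vertical distance $w>0$ satisfies
\[
w_t=(1+o(1))w_{xx}+o(1)w_x\qquad\text{for }b(t)\le x\le5.
\]
If there are no junctions, we take $b=-5$.

Otherwise $b(t)=o(1)$ is the left end of the common domain of the two graphs. The path joining the two arcs in the tree, closed by a vertical segment, bounds a disc. By the Gauss--Bonnet formula it has exactly three corners. So between the two arcs it consists of two edges, at angles $\pm\frac\pi3+o(1)$ with the axis. Its length from one graph to the other, at $x=b$, is therefore at most $Cw(b)$. Since $k\to0$ uniformly,
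\begin{equation}\label{eq:robin}
|w_x|\le o(1)\,w\qquad\text{at }x=b(t).
\end{equation}

Let $\varrho=\frac1{16}+16(t+\frac12)$ and $\Psi=\varrho^{-A}\big(\varrho-(x-\frac32)^2\big)_+^2$. For a large absolute constant $A$, the function $\Psi$ is a subsolution of the equation of $w$. It is initially supported in $[\frac54,\frac74]$, it vanishes at $x=\pm5$, and $\Psi_x\ge c\Psi$ near $x=0$. By \eqref{eq:robin}, a multiple of $\Psi$ cannot touch $w$ from below at $x=b(t)$. Hence $w\ge c\,g(\sigma_j)\Psi$. At time $t_L$ we have $\Psi\ge c$ on $[0,2]$, and so $g(\sigma_j+L)\ge c\,e^Lg(\sigma_j)$ with $c$ independent of $L$. For large $L$ this is a contradiction, and \eqref{eq:gap} follows.

By \eqref{eq:gap}, $g$ is bounded below, so all blowups have multiplicity one. A sector whose boundary contains $i$ junctions has limit angle $\pi-i\frac\pi3$, hence $i\le2$. A tree with three or more junctions has a sector with $i\ge3$. So there are at most two junctions, and the blowups are empty, lines, standard triods or standard crosses.

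\step{Step 4: conclusion.} Suppose that flips occur at points $(x_j,t_j)\to(x_0,T)$. By Step 1, $|x_j-x_0|/\sqrt{T-t_j}\to\infty$. Flips have Gaussian density $2$. Rescaling by $|x_j-x_0|$, we get a tangent flow with density at least $2$ at a point $(y,0)$ with $|y|=1$. This is impossible, because its half-lines have multiplicity one. By compactness there are no flips near time $T$, and Theorem~\ref{thm:reg} gives case 1 for empty blowups, lines and triods.

Finally, let $x_0$ be a limit point of a region as $t\to T$. In cases 1 and 2, pseudolocality shows that every sector at $x_0$ keeps an area bounded below. So if the area of the region tends to zero, case 3 occurs at $x_0$.
\end{proof}

In cases 2 and 3, pseudolocality shows that $x_0$ is an isolated singular point. Hence there are finitely many singular points.

\section{Stable and unstable collapses}\label{sec:stab}

\subsection{The spectrum of a shrinker}

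On a one-region shrinker $\Sigma$, let $\mathcal Lh=h_{ss}-\scal{x,\tau}h_s$ act on continuous functions with $\sum h_s=0$. Let $0=\mu_1<\mu_2\le\dots$ be the eigenvalues of $-\mathcal L$ in $L^2(\mu)$. The functions $x_1,x_2$ have eigenvalue $1$, and $|x|^2-1$ has eigenvalue $2$.

\begin{lemma}\label{lem:spec}
The spoon, the lens and the three-ray star have $\mu_5>2$. The other four shrinkers have $\mu_4<2$.
\end{lemma}

\begin{proof}
For the spoon and the three-ray star, $|x|^2-1$ has three simple zeros. On functions vanishing at these points, $\int(h_s^2-2h^2)\de\mu\ge0$, with equality only for multiples of $|x|^2-1$ on each nodal domain. If $\mu_5\le2$, a two-dimensional space of combinations of eigenfunctions would give equality. These functions are $C^1$ along the edges, so they are all multiples of $|x|^2-1$. This is a contradiction.

For the lens, put the half-lines on the $x_1$-axis and separate the four symmetry classes. Functions even in $x_2$ solve a Sturm--Liouville problem on a quarter of the loop followed by a half-line. On this path $|x|^2-1$ has one zero, so it is the second Neumann eigenfunction. The third Neumann eigenvalue and the second Dirichlet eigenvalue thus exceed $2$.

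Functions odd in $x_2$ vanish on the half-lines and solve a problem on the quarter loop. If they are even in $x_1$, Sturm comparison with $|x|^2-1$ shows that the second eigenvalue exceeds $2$. If they are odd in $x_1$, the first eigenvalue exceeds $2$, because $x_1x_2>0$ and $(\mathcal L+2)(x_1x_2)=2\tau_1\tau_2<0$. So there are exactly four eigenvalues not exceeding $2$.

Finally, the second variation of $\G$ along a form $u$ with $\sum u=0$ is
\[
\int\big((u_s-\scal{x,\tau}u)^2-2u^2\big)\de\mu .
\]
This is the formula of \cite{Chang}, after an integration by parts. The space of such forms is the orthogonal sum of the line spanned by $k$, on which $u_s-\scal{x,\tau}u=0$, and of the exact forms. If $\mu_4\ge2$, the only negative eigendirections are $k$, $\mathrm dx_1$ and $\mathrm dx_2$. These are the dilation and the translations, and they are compensated by varying the scale and the center of the Gaussian, as in \cite[Section 4]{CM}. So $\mu_4\geq 2$ contradicts item 2 of Theorem~\ref{thm:CG}.
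\end{proof}

On any regular network, the integral of $\partial_s(h^2\scal{x,\tau}e^{-|x|^2/2})$ vanishes. Expanding it, we obtain
\begin{equation}\label{eq:hardy}
\int|x|^2h^2\de\mu\le C\int(h^2+h_s^2+\phi^2h^2)\de\mu .
\end{equation}
So no $L^2(\mu)$ mass escapes to infinity when the right-hand side is bounded.

We say that $\Gamma_t$ is \emph{$\eta$-close} to $\Sigma$, with center $z$, if a rotation of $(\Gamma_t-z)/\sqrt{2(T_\Omega-t)}$ is $\eta$-close to $\Sigma$ in $C^1(B_{1/\eta})$. Here $\Omega$ corresponds to the region of $\Sigma$.

\begin{lemma}\label{lem:close}
Let $\eta$ be small, and let $\Gamma_t$ be $\eta$-close to $\Sigma$ for $t_0\le t\le t_1$. Let $T=T_\Omega$, and let $z$ be a center at time $t_1$.
\begin{enumerate}
\item At all these times $\Gamma_t$ is $\eta'$-close with center $z$, where $\eta'\to0$ as $\eta\to0$.
\item Let $\rho$ be a fixed large multiple of $\sqrt{T-t_0}$, and let $t\ge\frac12(t_0+T)$. In $B_{2\rho}(z)$ the network consists of $\partial\Omega$ and of one almost radial arc for each junction. It satisfies $|\partial_s^jk|\le C_jr^{-j-1}$, where $r=|x-z|+\sqrt{T-t}$.
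\item Along a sequence of such flows with $(T-t_1)/(T-t_0)\to0$, the rescaled networks at time $t_1$ subconverge smoothly on compact subsets of $\R^2$. If the limit is a translate of a shrinker, then it is congruent to $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\eta\to0$, on an interval where $T-t$ halves, the flow subconverges to a motion whose slices are congruent to $\sqrt{2(T-t)}\,\Sigma$. No Killing field is tangent to $\Sigma$, so this motion is a homothety. Hence the center moves by $o(1)\sqrt{T-t}$ on each such interval, and summing gives item 1.

For item 2, apply pseudolocality at $x$, starting from an earlier time $t'$ at which $\sqrt{T-t'}$ is a small multiple of $|x-z|$. Near the region, start from the time at which $T-t$ was slightly larger.

Item 2 gives the compactness in item 3. Unbounded arcs of a shrinker are radial, so the limit is then a one-region shrinker close to $\Sigma$. We conclude by Theorem~\ref{thm:CG}.
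\end{proof}

\subsection{Stable collapses}

\begin{lemma}\label{lem:expand}
Let $\mu_5>2$. There are $\alpha\in(0,1)$ and $\eta>0$ with the following property. In the setting of Lemma~\ref{lem:close}, let $h$ be caloric in $B_{2\rho}(z)$ with $|h|\le1$, and let $\chi$ be a cutoff in this ball which equals $1$ on $B_\rho(z)$. Then, in rescaled variables,
\begin{equation}\label{eq:decay}
\operatorname{dist}_{L^2(\mu)}(\chi h,W)\le Ce^{-(2+\alpha)\sigma},
\end{equation}
with $C$ independent of $t_1$. If the closeness holds up to time $T$, there is $w\in W$ such that $|\partial_s^j(h-w)|\le Cr^{2+\alpha-j}$ for $j\le2$ and small $r$.
\end{lemma}

\begin{proof}
Choose $\alpha$ with $2+2\alpha<\mu_5$. By \eqref{eq:hardy} and Rellich's theorem, for small $\eta$ every $f$ orthogonal to $W$ satisfies
\[
\int(f_s^2+\tfrac12\phi^2f^2)\de\mu\ge(2+2\alpha)\int f^2\de\mu .
\]
The elements of $W$ are exact solutions. So we may apply \eqref{eq:mono} to $\chi h-w_\sigma$, where $w_\sigma\in W$ is the best approximation at time $\sigma$. The cutoff contributes $O(\exp(-ce^{2\sigma}))$, and \eqref{eq:decay} follows.

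The same estimates give $\|w_{\sigma+1}-w_\sigma\|_{L^2(\mu)}\le Ce^{-(2+\alpha)\sigma}$ at time $\sigma+1$. Write an element of $W$ as $a+\scal{b,x-z}+c(|x-z|^2+2(t-T))$. Its norm is comparable to $|a|+|b|e^{-\sigma}+|c|e^{-2\sigma}$. Hence $w_\sigma$ converges to some $w\in W$, and $\|\chi h-w\|_{L^2(\mu)}\le Ce^{-(2+\alpha)\sigma}$.

Now apply the monotonicity formula, centered at $(x,t)$, to $|\chi h-w|$, starting from time $T-4r^2$. With the Cauchy--Schwarz inequality, it gives $|h-w|(x,t)\le Cr^{2+\alpha}$. Interior estimates at scale $r$ bound the derivatives.
\end{proof}

\begin{prop}\label{prop:stable}
Let $(\Gamma^p)$ be a family. Suppose that the flow of $\Gamma^{p_0}$ has one singular point at its first singular time, and that the blowups there are rotations of a shrinker $\Sigma$ with $\mu_5>2$. Then, for all $p$ near $p_0$, the first singular time is $T(p)=T_\Omega(p)$ and is a stable collapse modelled on $\Sigma$. The convergence is exponential, and the networks $M^p$ of Definition~\ref{def:simple} are tame.
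\end{prop}

\begin{proof}
Take $\eta$ as in Lemma~\ref{lem:expand}, and $t_0$ such that the flow of $p_0$ is $\frac\eta2$-close from $t_0$ on. By pseudolocality, nearby flows stay regular outside a small ball around the singular point until slightly after $T(p_0)$, as long as they exist.

Suppose that $p_j\to p_0$, and that $\eta$-closeness first fails at times $t_j<T_\Omega(p_j)$. Then $t_j\to T(p_0)$. Let $z_j$ be the center at time $t_j$. The caloric form
\[
u_0=\scal{x-z_j,\nu}+2(T_\Omega-t)k
\]
has zero period around $\Omega$, by the formula for the area. So it has a bounded potential in $B_{2\rho}(z_j)$. In rescaled variables, this potential is $2e^{-2\sigma}$ times a primitive of $\phi$. By \eqref{eq:decay}, the limit in item 3 of Lemma~\ref{lem:close} satisfies
\[
\phi=\scal{b,\tau}+c\scal{x,\tau}
\]
for some $b\in\R^2$ and $c\in\R$. After a translation, $b=0$. The invariance of $\G$ under rotations gives $\int\phi\scal{x,\tau}\de\mu=0$, so $c=0$. The limit is therefore congruent to $\Sigma$, which contradicts the choice of $t_j$.

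So nearby flows remain $\eta$-close until time $T_\Omega(p)$, and their centers converge to a point $x(p)$, continuous in $p$. Apply Lemma~\ref{lem:expand} to $u_0$, now centered at $x(p)$. Since $\phi\to0$, the function $w$ is constant. Hence $\phi=O(e^{-\alpha\sigma})$ on compact sets, and the rescaled flow converges exponentially.

At time $T(p)$ we have $\partial_su_0=-k\scal{x-x(p),\tau}$. So $|k|\le C|x-x(p)|^{\alpha-1}$, uniformly in $p$. Thus the arcs are $C^1$ up to $x(p)$, with tangents jointly continuous in $p$. By pseudolocality their directions are those of the half-lines of the blowup. For the lens and the star, $M^p$ is therefore conical with a line or a triod. For the spoon, it has a corner at the other end of the erased edge.

Let $u$ be a variation, and let $T'$ be the derivative of $T(p)$ in the same direction. The variation of the networks at time $T(p)-\eps$ is $\hat u=u+T'k$, which has zero period around $\Omega$. By Lemma~\ref{lem:max}, its potential is bounded in $B_{2\rho}$. By Lemma~\ref{lem:expand}, $\hat u=w_s+O(r^{1+\alpha})$, locally uniformly in $p$. So $\hat u$ is bounded. Moreover, the derivative in $p$ of a junction of $\Omega$ at time $T(p)-\eps$ converges uniformly as $\eps\to0$. Hence $x(p)$ is $C^1$. Away from $x(p)$, interior estimates show that $\hat u$ converges smoothly, locally uniformly in $p$. This proves tameness.
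\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
By pseudolocality only one region collapses, so (H) holds. By Theorem~\ref{thm:class}, all blowups are rotations of the given one. Apply Lemma~\ref{lem:spec} and Proposition~\ref{prop:stable} to the motions starting from a chart of $\mathcal N_G$. The Type~I bound is item 2 of Lemma~\ref{lem:close}.
\end{proof}

\subsection{Unstable collapses}

\begin{prop}\label{prop:unstable}
Let $(\Gamma^p)$ be a rich family. Suppose that, for every $p$, the first singular time equals $T_\Omega(p)$ for a fixed region $\Omega$, and that no other region collapses at this time. Then, for some $p$, the blowups at the point $x(p)$ where $\Omega$ collapses have $\mu_5>2$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:class}, the limit energy $\Theta(p)$ at $x(p)$ takes at most seven values. Let $p_0$ minimize it, and let $\Sigma$ be a blowup for $p_0$. Suppose, for a contradiction, that $\mu_4<2$. All flows are rescaled at $(x(p),T_\Omega(p))$. The point $x(p)$ is continuous in $p$, by pseudolocality on small annuli around it.

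\step{Step 1: uniform closeness.} Given $\eta$, choose $\sigma_0$ such that the flow of $p_0$ is $\frac\eta2$-close for $\sigma\ge\sigma_0$. We claim that all nearby flows are $\eta$-close for all $\sigma\ge\sigma_0$. Otherwise there are $p_j\to p_0$ with first failure times $\sigma_j\to\infty$. By monotonicity and the minimality of $\Theta(p_0)$,
\[
\G(\widetilde\Gamma^{p_j}_{\sigma_j-1})-\Theta(p_j)\to0 .
\]
So the limit in item 3 of Lemma~\ref{lem:close} is a shrinker, hence a rotation of $\Sigma$. This is a contradiction. It follows also that the blowups of all nearby flows are rotations of $\Sigma$.

\step{Step 2: a three-annulus lemma.} Let $n\ge4$ be the number of eigenvalues below $2$, and fix $a\in(\mu_n,2)$. Write $\|h\|_\sigma$ for the $L^2(\mu)$ norm at time $\sigma$. If $\eta$ is small, global caloric functions satisfy
\begin{equation}\label{eq:three}
\|h\|_{\sigma+1}\ge e^{-a}\|h\|_\sigma\quad\Longrightarrow\quad\|h\|_{\sigma+2}\ge e^{-a}\|h\|_{\sigma+1}.
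\end{equation}
Indeed, take counterexamples with $\eta\to0$ and $\|h\|_{\sigma+1}=1$. They subconverge to a solution of $\partial_\sigma h=\mathcal Lh$ on $\Sigma$. By \eqref{eq:mono} and \eqref{eq:hardy}, the norms converge at all times after the initial one. The limit violates the logarithmic convexity of the norm, because $a$ is not an eigenvalue.

\step{Step 3: a disc of perturbations.} By richness, we can choose $n-1$ directions at $p_0$ whose variations have zero periods and whose potentials, together with the constants, approximate the first $n$ eigenfunctions at time $\sigma_0$. Take $\sigma_0$ large and the approximation good. By the same compactness, the first inequality in \eqref{eq:three} then holds strictly at $\sigma_0$ for all nonzero functions in their span.

The areas of the regions have independent differentials, again by richness. So there is a small closed $C^1$ disc $B$ through $p_0$, tangent to these directions, on which all areas are constant. For $p\in B$, let $Y^p$ be the $n$-dimensional space of potentials of variations tangent to $B$. By continuity and \eqref{eq:three},
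\begin{equation}\label{eq:slow}
\|h\|_{\sigma_0+i+1}\ge e^{-a}\|h\|_{\sigma_0+i}\qquad\text{for all }i\in\mathbb N,\ h\in Y^p,\ p\in B.
\end{equation}
By Dini's theorem, $\G(\widetilde\Gamma^p_\sigma)\to\G(\Sigma)$ uniformly on $B$.

Let $p_j\in B$ and $\sigma_j\to\infty$, with $\sigma_j-\sigma_0\in\mathbb N$. Along a subsequence, the flows around time $\sigma_j$ converge to a rotation of $\Sigma$. Orthonormal bases of $Y^{p_j}$ at time $\sigma_j$ converge to $n$ orthonormal ancient solutions, which by \eqref{eq:slow} grow at most like $e^{a|\sigma|}$ as $\sigma\to-\infty$. So they span the first $n$ eigenfunctions.

\step{Step 4: a bounded quantity with a large gradient.} Let $f$ be an eigenfunction with eigenvalue below $2$ which is not affine. Normalize the networks close to $\Sigma$ by the rigid motion which brings a given junction, with its tangents, to that of $\Sigma$. The normalized variation induced by $f_s$ is $f_s$ minus the normal component of a Killing field. It is nonzero at some point $y\in\Sigma$, since $f\notin W$. Let $\Xi_\sigma(p)$ be the position at which the normalized $\widetilde\Gamma^p_\sigma$ crosses a short normal segment at $y$. This is a $C^1$ function on $B$, bounded uniformly in $\sigma$.

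By Step 3, there are $h_j\in Y^{p_j}$ with $\|h_j\|_{\sigma_j}=1$ which converge to a multiple of $f$. By \eqref{eq:slow}, they come from tangent vectors to $B$ of size at most $Ce^{a\sigma_j}$. The corresponding variation of the rescaled network is $\frac12e^{2\sigma_j}\partial_sh_j$, up to a translation. Hence $|\nabla\Xi_{\sigma_j}(p_j)|\ge ce^{(2-a)\sigma_j}$. The sequence $p_j$ was arbitrary, so $\inf_B|\nabla\Xi_{\sigma_j}|\to\infty$. This is impossible for uniformly bounded functions on a fixed disc.
\end{proof}

\section{Generic flows}\label{sec:gen}

In this section $(\Gamma^p)$ is a rich family, $T(p)$ is the first singular time of the motion starting from $\Gamma^p$, and the times $T_\Omega(p)$ are pairwise distinct. Thus Theorem~\ref{thm:class} applies. The function $T$ is lower semicontinuous. It is finite, because the caloric function $|x|^2+2t$ is bounded by its initial maximum.

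\subsection{Flips}

Suppose that the flow of $p_0$ has a standard cross as a blowup at $(x_0,T_0)$, where $T_0=T(p_0)$. Let $\ell(t,p)$ be the length of the shrinking edge $e$. For a form $u$ with $\sum u=0$, let $V$ be the vector at each end of $e$ with $\scal{V,\nu}=u$ on the three edges, and set
\[
\delta\ell[u]=-\int_eku\de s-\sum_{\text{ends of }e}\scal{V,\tau}.
\]
Then $\partial_t\ell=\delta\ell[k]$, and the derivative of $\ell$ in $p$ is $\delta\ell[u]$, where $u$ is the variation. If a region collapses at time $T_0$, we restrict in the next lemma to parameters which keep its area fixed.

\begin{lemma}\label{lem:cross}
In a neighborhood of $(x_0,T_0)$ which does not depend on $p$ near $p_0$, the flows consist of $e$ and four arms. There $k$ and $k_s$ are bounded, and the variations are bounded in $H^1$. The derivatives in $(t,p)$ of $\ell$ and of the two junctions have limits as $(t,p)\to(T_0,p_0)$ with $t<T(p)$.
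\end{lemma}

\begin{proof}
Take $r$ small. At time $T_0-r^2$, and at scale $r$, the flow of $p_0$ is close to the cross in a large ball and has small curvature. The same holds for nearby $p$. By pseudolocality, the hypotheses of Lemma~\ref{lem:tree} hold at this scale until time $T_0+r^2$, as long as the flow exists. Together with Lemma~\ref{lem:max}, this gives the bounds.

At a small fixed distance $d$ from the junctions, $k$ and the variations converge as $(t,p)\to(T_0,p_0)$. This follows from interior estimates and from continuity in $p$ at earlier times. By the $H^1$ bound, their values at the ends of the arms differ from these by $O(\sqrt d)$. So the latter converge too, and they determine $V$.
\end{proof}

\begin{lemma}\label{lem:approx}
Let $w$ be admissible along the flow of $p_0$ just before $T_0$, with zero period around a collapsing region, if there is one. Suppose that $w$ and $w_s$ are bounded near each cross. For small $r$ there is a variation $u$, with the periods of $w$, such that $\|u-w\|_*\le Cr^2$ on $[T_0-r^2,T_0)$. At each cross, $|\delta\ell[u]-\delta\ell[w]|\le Cr^{1/3}$ for $t$ close to $T_0$.
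\end{lemma}

\begin{proof}
By richness, choose $u$ with the right periods and with $\|u-w\|_*\le r^2$ at time $T_0-r^2$. Lemma~\ref{lem:max} gives the first bound. In a ball of radius $2r$ around a cross, the potential of $u$ then oscillates by at most $Cr$. Lemma~\ref{lem:tree} at scale $r$ gives $\|u_s\|_{L^2(B_r)}\le Cr^{-1/2}$. Averaging over a piece of length $d$ of an arm, we find $|u-w|\le C(r^2/d+\sqrt{d/r})$ at its end. Take $d=r^{5/3}$.
\end{proof}

We shall use the following form $w$. Take two arms at one end of $e$, with arclength $s$ measured from the junction. Let the potential equal $s$ on one of them and $-s$ on the other, cut off at a fixed distance, and let it vanish elsewhere. This form is exact and admissible, and $\delta\ell[w]=\pm2/\sqrt3$. By Lemma~\ref{lem:approx}:
\begin{equation}\label{eq:signs}
\text{there is a variation with zero periods and prescribed signs of }\lim_{t\to T_0}\delta\ell\text{ at all crosses.}
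\end{equation}

\subsection{Simple singularities are open and dense}

\begin{prop}\label{prop:open}
Suppose that $T(p_0)$ is simple. Then, for $p$ near $p_0$, the time $T(p)$ is simple, of the same type, and continuous in $p$. For small $\delta>0$, the networks at time $T(p)+\delta$ form a rich family near $p_0$.
\end{prop}

\begin{proof}
For a stable collapse, Proposition~\ref{prop:stable} gives the first claim and the tameness of $(M^p)$.

For a flip, Lemma~\ref{lem:cross} gives $\partial_t\ell\le-c$ near $(T_0,p_0)$, and pseudolocality excludes other singularities. So nearby flows have a flip, at a time $T(p)$ which is continuous in $p$. Apply Lemma~\ref{lem:cross} at each $p$. The solutions of $\ell(t,p)=\eps$ converge to $T(p)$ in $C^1$ as $\eps\to0$, and $T'=-\delta\ell[u]/\delta\ell[k]$, evaluated at time $T(p)$. The same lemma shows that $(M^p)$ is tame.

In both cases Proposition~\ref{prop:cont} provides the family at time $T(p)+\delta$. The variations of $M^p$ are the limits of $u+T'k$.

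Let $\alpha$ be a test form for $M^p$; for the spoon, extend it by zero near the erased edge. Apply Lemma~\ref{lem:approx} with $w=\alpha$. For a collapse $T'=0$, since the period around $\Omega$ vanishes. For a flip $T'=O(r^{1/3})$, since $\delta\ell[\alpha]=0$. Hence $\alpha$ is approximated in $\|\cdot\|_*$ by variations of $M^p$. By \eqref{eq:trace} and Proposition~\ref{prop:dense}, the new family is rich.
\end{proof}

\begin{prop}\label{prop:generic}
The parameters $p$ for which $T(p)$ is simple are dense.
\end{prop}

\begin{proof}
The restriction of a rich family to an open set is rich, so it suffices to find one such parameter.

\step{Case 1: a region collapses at time $T(p)$ for every $p$.} After restricting to an open set, it is always the same region $\Omega$. We claim that no flow has a cross at time $T(p)$. If the flow of $p_0$ had one, then by \eqref{eq:signs} and Lemma~\ref{lem:cross} there would be a curve $p(\xi)$ through $p_0$ on which $T=T_0$ and $\partial_\xi\ell\le-c$ for $t$ near $T_0$. This would give $\ell(t,p(\xi))\le\ell(t,p_0)-c\xi<0$ for $\xi>0$ and $t$ close to $T_0$, which is absurd. So each flow has a single singular point. Propositions~\ref{prop:unstable} and~\ref{prop:stable} give a stable collapse for some $p$.

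\step{Case 2: no region collapses at time $T_0=T(p_0)$, for some $p_0$.} The singular points are then crosses, with lengths $\ell_1,\dots,\ell_n$. By \eqref{eq:signs} and Lemma~\ref{lem:cross}, there is a segment of parameters $\xi$, with $p_0$ at $\xi=0$, such that near $(T_0,0)$
\[
\partial_\xi\ell_1\le-c,\qquad\partial_\xi\ell_i\ge c\quad\text{for }i\ge2 .
\]
Near time $T_0$, these flows can become singular only when some $\ell_i$ tends to zero.

Fix a small $\xi>0$, and let $T$ attain its minimum on $[0,\xi]$ at $\xi'$. Before the time $T(\xi')$ all these flows are smooth, so we can integrate the two inequalities. If $\xi'>0$, the lengths $\ell_i(\cdot,\xi')$ with $i\ge2$ stay above $c\xi'$. So in every case $\ell_1(t,\xi')\to0$ as $t\to T(\xi')$. Since
\[
0<\ell_1(t,\xi)\le\ell_1(t,\xi')-c(\xi-\xi'),
\]
we get $\xi'=\xi$. Thus $T$ is strictly decreasing, and for $\xi>0$ only the first edge shrinks.

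A monotone function is differentiable almost everywhere. Let $\xi>0$ be a point of differentiability of $T$. For $\xi''>\xi$ close to $\xi$,
\[
\ell_1(T(\xi''),\xi)\ge c(\xi''-\xi)\ge c'\big(T(\xi)-T(\xi'')\big).
\]
Hence the limit of $\partial_t\ell_1$ at time $T(\xi)$ is negative, and $T(\xi)$ is a flip.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal O_i$ be the set of initial networks with the following two properties. The first $i$ singular times are simple, and on each of the first $i+1$ intervals of smoothness the times $T_\Omega$ are pairwise distinct. We impose no further condition once the network has become a closed curve.

In a rich family the areas have independent differentials, so the times $T_\Omega$ are distinct on an open and dense set of parameters. The motions starting from a chart of $\mathcal N_G$ form a rich family. By induction, Propositions~\ref{prop:open} and~\ref{prop:generic} show that every $\mathcal O_i$ is open and dense. By Baire's theorem, $\bigcap_i\mathcal O_i$ is dense.

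Let $\Gamma_0$ belong to this intersection, and suppose that its flow has infinitely many singular times. They increase to a finite limit $T$, since $\max(|x|^2+2t)$ is nonincreasing. At most $m$ of them are collapses, so eventually all of them are flips. Hypothesis (H) holds at $T$, because two regions violating it would both have $T_\Omega=T$ on all late intervals of smoothness. Theorem~\ref{thm:class} then excludes flips near $T$, a contradiction.

So the flow has finitely many singular times. A network with junctions cannot flow smoothly forever. Hence, after exactly $m$ stable collapses and finitely many flips, the network is a closed embedded curve, and it shrinks to a round point \cite{GH,Grayson}.

Let $\mathcal O$ be the set of all initial networks whose flow behaves in this way and has distinct times $T_\Omega$ on every interval of smoothness. We have shown that it is dense. Applying Proposition~\ref{prop:open} at each of the finitely many singular times, we see that it is open and that item 3 holds. Uniqueness of the continuations is part of Proposition~\ref{prop:cont}. Item 2 follows from Definition~\ref{def:simple}; at a flip the blowup is unique because the curvature is bounded.
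\end{proof}

\end{document}
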